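\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm_intro}{Theorem}
\newtheorem{cor_intro}[thm_intro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Hb}{\overline{\mathbb{H}^n}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\vola}{\mathrm{Vol}_{\mathrm{alg}}}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\bb}{\partial}
\newcommand{\calS}{\mathcal{S}}

\title[Simplicial volume of branched coverings]{The simplicial volume of branched coverings of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a closed manifold $N$ maps with degree $d$ onto a closed hyperbolic $n$-manifold $M$, then its simplicial volume satisfies $\|N\|\geq d\|M\|$. We prove that, for $n\geq 4$, this inequality is strict for every regular covering of $M$ branched along a totally geodesic submanifold $\Sigma$ of codimension two. In particular, it is strict for the Gromov--Thurston manifolds. The gap is at least $\eta\cdot d\cdot\vol(M)$, where $\eta>0$ depends only on $n$ and on the proportion of $M$ lying near $\Sigma$.

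We also show that drilling $\Sigma$ out of $M$ strictly increases the simplicial volume.
\end{abstract}

\maketitle

\section*{Introduction}
The simplicial volume $\|M\|$ of a closed oriented manifold is the $\ell^1$-seminorm of its real fundamental class~\cite{Gromov}. For a compact manifold with boundary one uses the relative class and writes $\|M,\bb M\|$. Unless they appear as submanifolds, our manifolds are connected and oriented.

Gromov and Thurston~\cite{Gromov,Thurston} computed this invariant for a closed hyperbolic $n$-manifold $M$. It equals $\vol(M)/v_n$, where $v_n$ is the volume of a regular ideal $n$-simplex. Hence a map $f\colon N\to M$ of degree $d>0$ gives
\begin{equation}\label{degree:eq}
\|N\|\geq d\cdot\|M\|=d\cdot\frac{\vol(M)}{v_n}\ .
\end{equation}
If $N$ is also hyperbolic, then equality forces $f$ to be homotopic to a covering \cite[Theorem 6.4]{Thurston}. The proof relies on the hyperbolic structure of $N$, and it does not extend to the closest relatives of hyperbolic manifolds, namely their branched coverings.

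\subsection*{Branched coverings}
Let $\Sigma\subseteq M$ be a nonempty closed embedded totally geodesic submanifold of codimension two, possibly disconnected. A map $f\colon N\to M$ of closed manifolds is a \emph{regular branched covering with branch locus $\Sigma$} if it is a regular covering over $M\setminus\Sigma$ and is modelled on $(x,\zeta)\mapsto (x,\zeta^k)$, $k\geq 2$, near each point of $f^{-1}(\Sigma)$. By regularity, $k$ depends only on the component of $\Sigma$. The best known examples are the cyclic coverings from which Gromov and Thurston~\cite{GT} obtained negatively curved manifolds with no hyperbolic metric, in every dimension $n\geq4$.

For $n=2$,inequality~\eqref{degree:eq} is strict for branched coverings by the Riemann--Hurwitz formula. For $n=3$, strictness follows from geometrization (see Hamenst\"adt~\cite[Proposition 4.3 and Remark 1]{Ham}). Both arguments put a new hyperbolic structure on $N$, which is in general impossible when $n\geq 4$. In these dimensions the weak inequality is recorded in~\cite[Section 1]{FM2}. To our knowledge, it was not known whether it is strict, even for the Gromov--Thurston manifolds.

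We settle this question. Let $\dens(M,\Sigma)\in(0,1]$ be the volume of the $1$-neighbourhood of $\Sigma$ divided by the volume of $M$.

\begin{thm_intro}\label{main:thm}
For every $n\geq 4$ and $c>0$ there is $\eta=\eta(n,c)>0$ with the following property. If $\dim M=n$ and $\dens(M,\Sigma)\geq c$, then every regular branched covering $N\to M$ of degree $d$ with branch locus $\Sigma$ satisfies
$$
\frac{\|N\|}{d\cdot\vol(M)}\geq\frac{1}{v_n}+\eta\ .
$$
In particular, $\|N\|>d\cdot\|M\|$.
\end{thm_intro}

Since $\eta$ does not depend on the covering, we obtain the following.

\begin{cor_intro}
Let $M_k$, $k\geq 2$, be the $k$-fold cyclic branched coverings of Gromov and Thurston associated to a pair $(M,\Sigma)$, where $\dim M\geq 4$. Then
$$
\inf_{k\geq 2}\frac{\|M_k\|}{k}>\|M\|\ .
$$
\end{cor_intro}

\subsection*{Drilled manifolds}
Let $M_\Sigma$ be the complement in $M$ of an open tubular neighbourhood of $\Sigma$. In dimension three, Thurston proved that $M_\Sigma$ has larger simplicial volume than $M$ \cite[Section 6.5]{Thurston}. In higher dimensions these manifolds, which were studied by Belegradek~\cite{Bel}, are not hyperbolic. Thurston's inequality holds for them nonetheless.

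\begin{thm_intro}\label{drill:thm}
For every $n\geq 4$ and $c>0$ there is $\eta=\eta(n,c)>0$ such that, if $\dim M=n$ and $\dens(M,\Sigma)\geq c$, then
$$
\frac{\|M_\Sigma,\bb M_\Sigma\|}{\vol(M)}\geq\frac{1}{v_n}+\eta\ .
$$
\end{thm_intro}

Our constants come from a compactness argument. We do not estimate them, and we do not know whether they may be chosen linear in $c$.

\subsection*{Efficient cycles and dihedral angles}
Our model is the work of Bucher, Frigerio and Pagliantini~\cite{BFP} on hyperbolic manifolds with geodesic boundary, which makes a theorem of Jungreis~\cite{Jung} quantitative. They observe that a cycle of norm close to $\vol(M)/v_n$ consists mostly of almost regular ideal simplices. For $n\geq 4$ such simplices cannot fit together along the boundary, because their dihedral angle does not divide $\pi$. A similar obstruction appears in~\cite{FFM}.

A branch locus, unlike a boundary, need not contain any face of the cycle. We therefore use the same angle in a different way. Regular simplices never close up around a face of codimension two, so an efficient cycle becomes symmetric under all the rotations about its triangles. The passage from the angle to a dense group of reflections goes back to Jungreis~\cite{Jung} (see also~\cite{FGM}).

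This symmetry lets us replace the volumes of $n$-simplices in $N$ by the areas of triangles. The sharp volume bound for $n$-simplices in CAT$(-1)$ spaces is not available (compare Yamaguchi's conjecture \cite{Yam}, \cite[Section 1]{FM2}), while the sharp area bound for triangles is classical. The main new step is Proposition~\ref{degree:prop}, which transfers information from dimension $n$ to dimension two with no control on the lengths of the edges.

\section{Simplicial volume and branched coverings}\label{prelim:sec}
Throughout the paper $n\geq 4$. We denote by $G$ the full isometry group of $\Hy^n$ and by $\epsilon\colon G\to\{\pm1\}$ the orientation character. The preimage $\widetilde\Sigma\subseteq\Hy^n$ of $\Sigma$ is a disjoint union of $(n-2)$-planes.

We prove Theorems~\ref{main:thm} and~\ref{drill:thm} together. In the first case we set $W=N$. In the second we set $W=M_\Sigma$ and $d=1$, and we let $f\colon (W,\bb W)\to(M,\Sigma)$ collapse the boundary circles and map the interior of $W$ homeomorphically onto $M\setminus\Sigma$. We pull back the metric of $M$ to the preimage of $M\setminus\Sigma$ in the universal covering $\widetilde W$, and we denote by $X$ the metric completion. Thus $X=\widetilde W$ in the first case, while in the second $X$ is obtained from $\widetilde W$ by collapsing lines in the boundary.

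The group $\Lambda=\pi_1(W)$ acts on $X$, and $f$ lifts to an equivariant $1$-Lipschitz map $D\colon X\to\Hy^n$. We denote by $D$ also the composition $\widetilde W\to X\to\Hy^n$.

\begin{lemma}\label{X:lemma}
The space $X$ is {\rm CAT}$(-1)$, and $\Lambda$ is torsion-free. If $P$ is a component of $\widetilde\Sigma$ and $\ell$ is a loop in $X\setminus D^{-1}(P)$, then the linking number of $D\circ\ell$ with $P$ is not $\pm1$.
\end{lemma}
\begin{proof}
The space $X$ is complete and simply connected. Near $D^{-1}(\widetilde\Sigma)$ its metric is the warped product
$$dr^2+\cosh^2 r\, g_{\Hy^{n-2}}+\sinh^2 r\,d\theta^2\ ,$$
with $\theta\in\R/2\pi k\Z$ or $\theta\in\R$. This is CAT$(-1)$ by the theorem of Alexander and Bishop~\cite{AB} (see~\cite[Section 4]{FM1}). So $X$ is CAT$(-1)$ by the Cartan--Hadamard theorem~\cite[II.4.1]{BH}. An element of finite order of $\Lambda$ fixes a point of $X$, and point stabilizers are trivial or infinite cyclic. Hence $\Lambda$ is torsion-free.

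If $W=N$, the fundamental group of $X\setminus D^{-1}(P)$ is normally generated by meridians. The image of each of them links $P$ exactly $k$ times, where $k\geq2$ depends only on $P$. If $W=M_\Sigma$, the angle around $P$ lifts to a real function on the simply connected set $X\setminus D^{-1}(\widetilde\Sigma)$. This function extends continuously to $X\setminus D^{-1}(P)$, so all the linking numbers vanish.
\end{proof}

For $x_0,\ldots,x_n\in\Hb$ we denote by $\vola(x_0,\ldots,x_n)$ the signed volume of the geodesic simplex $[x_0,\ldots,x_n]$. This is an alternating cocycle. If $\Omega\subseteq M$ is a Borel set, then $\vola^\Omega$ denotes the signed volume of the part of the simplex lying over $\Omega$.

By a \emph{chain} we mean a finite real combination of $\Lambda$-orbits of tuples of points of $\widetilde W$, with the usual boundary operator. A tuple is \emph{peripheral} if it lies in a single component of $\bb\widetilde W$. Such a component is sent to a subset of $X$ that $D$ maps isometrically onto a component of $\widetilde\Sigma$.

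\begin{lemma}\label{cycle:lemma}
For every $\varepsilon>0$ there is an alternating $n$-chain $z=\sum a_\sigma\sigma$ such that:
\begin{enumerate}
\item $\sum|a_\sigma|\leq\|W,\bb W\|+\varepsilon$;
\item $\bb z$ is a combination of peripheral tuples;
\item $\sum a_\sigma\vola^\Omega(D\sigma)=d\cdot\vol(\Omega)$ for every Borel set $\Omega\subseteq M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a relative fundamental cycle of norm at most $\|W,\bb W\|+\varepsilon$. Replace each simplex by the tuple of vertices of one of its lifts, and alternate. This gives (1) and (2). The straightening of the image of the cycle in $M$ has boundary in $\Sigma$ and represents $d$ times the generator of $H_n(M,\Sigma)\cong H_n(M)$. It therefore covers almost every point with algebraic multiplicity $d$, which is (3).
\end{proof}

\section{Geometric properties of straight cycles}\label{straight:sec}

\subsection*{Regular ideal simplices}
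We use the hyperboloid model in $\R^{n,1}$. For $k\geq1$, a \emph{regular $k$-simplex} is a $(k+1)$-tuple of future null vectors whose pairwise products equal $-1$. For $k=1,2,3$ we speak of \emph{edges}, \emph{triangles} and \emph{tetrahedra}, and we use the same names for the ideal simplices that they span. An edge $(v,w)$ is thus a geodesic with a marked \emph{midpoint} $(v+w)/\sqrt2$. The group $G$ acts transitively on regular $k$-simplices.

We fix a positively oriented regular $n$-simplex $(w_0,\ldots,w_n)$, and we set
$$e_0=(w_0,w_1),\qquad T_0=(w_0,w_1,w_2)\ .$$
The stabilizers of $e_0$ and $T_0$ are denoted by $K_1\cong O(n-1)$ and $K_2\cong O(n-2)$. Let $r_i$ be the reflection fixing all the $w_j$ with $j\neq i$. For a permutation $\tau$, let $s_\tau\in G$ send each $w_i$ to $w_{\tau(i)}$.

\begin{thm}[\cite{HM}; see also \cite{FFM}]\label{HM:thm}
Every geodesic $n$-simplex has volume at most $v_n$. If the volumes of a sequence of simplices tend to $v_n$, then, after applying suitable elements of $G$, their vertices converge in $\Hb$ to $w_0,\ldots,w_n$.
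\end{thm}

The next lemma is well known~\cite{Jung,FGM}. It is the form in which we use the dihedral angle.

\begin{lemma}\label{dense:lemma}
The reflections $r_0,\ldots,r_n$ generate a dense subgroup of $G$, and $r_3,\ldots,r_n$ generate a dense subgroup of $K_2$.
\end{lemma}
\begin{proof}
The dihedral angle $\alpha$ of the regular ideal simplex satisfies $2\cos\alpha=2/(n-1)$. For $n\geq4$ this is not an algebraic integer, so $\alpha/\pi$ is irrational. Let $\nu_i$ be a unit normal to the mirror of $r_i$. The Lie algebra of a closed subgroup containing $r_i$ and $r_j$ then contains $\nu_i\wedge\nu_j$. The vectors $\nu_0,\ldots,\nu_n$ span $\R^{n,1}$, and $\nu_3,\ldots,\nu_n$ span the orthogonal complement of $T_0$. So each closure contains the identity component of the relevant group, and it also contains a reflection.
\end{proof}

\subsection*{Volume form}
We now express the volume of an $n$-simplex as an integral over one of its triangles. The construction is a standard descent in the simplicial de Rham complex (compare~\cite{Dupont}).

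For $x\in\Hb$ and a bounded $k$-form $\omega$, $k\geq2$, set
\begin{equation}\label{cone:eq}
(I_x\omega)_y(u_1,\ldots,u_{k-1})=-\int_0^{d(y,x)}\omega(\dot c,Y_1,\ldots,Y_{k-1})\,ds\ .
\end{equation}
Here $c$ is the unit speed geodesic from $y$ to $x$, and $Y_i$ is the normal Jacobi field that starts from the normal component of $u_i$ and vanishes at $x$. Up to sign, the integral of $I_x\omega$ over a simplex is the integral of $\omega$ over its cone from $x$. If $\omega$ is closed, then $dI_x\omega=\omega$.

Since $|Y_i(s)|\leq e^{-s}|u_i|$, we have $\|I_x\omega\|_\infty\leq\|\omega\|_\infty$. Moreover, $I_x\omega$ depends continuously on $(x,\omega)$, for locally uniform convergence of uniformly bounded forms. If $x\in\Hy^n$, then $I_x$ preserves smoothness. If $x$ is ideal, then $I_x$ preserves the class of forms with bounded derivatives of all orders, as one sees by placing $x$ at infinity in the upper half-space.

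For $m\leq n-1$, let $A(x_1,\ldots,x_m)$ be obtained by applying $I_{x_1}\cdots I_{x_m}$ to the volume form, with the sign chosen so that
$$
\int_{[y_0,\ldots,y_{n-m}]}A(x_1,\ldots,x_m)=\vola(y_0,\ldots,y_{n-m},x_1,\ldots,x_m)\ .
$$
This identity determines $A$. So $A$ is alternating in the $x_i$, and
\begin{equation}\label{equivA:eq}
g^*A(gx_1,\ldots,gx_m)=\epsilon(g)A(x_1,\ldots,x_m)\qquad (g\in G).
\end{equation}
We define a $2$-form by
\begin{equation}\label{Theta:eq}
\Theta(x_2,\ldots,x_n)=\sum_{j=2}^n(-1)^jA(x_2,\ldots,\widehat{x_j},\ldots,x_n)\ .
\end{equation}

\begin{lemma}\label{Theta:lemma}
The forms $\Theta(x_2,\ldots,x_n)$ are closed and uniformly bounded, and $\Theta$ is an alternating cocycle in the $x_i$. Moreover:
\begin{enumerate}
\item $\int_{[x_0,x_1,x_2]}\Theta(x_2,\ldots,x_n)=\vola(x_0,\ldots,x_n)$;
\item $\Theta(w_2,\ldots,w_n)$ vanishes at infinity, and $\Theta(x_2,\ldots,x_n)$ converges to it uniformly on $\Hy^n$ when $x_i\to w_i$ for every $i$.
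\end{enumerate}
\end{lemma}
\begin{proof}
By the cocycle identity for $\vola$ and Stokes' theorem, $\Theta(x_2,\ldots,x_n)=dA(x_2,\ldots,x_n)$. So it is closed. It is a cocycle because~\eqref{Theta:eq} exhibits it as a coboundary. In (1), only the term $j=2$ contributes.

The convergence in (2) is uniform on compact sets by continuity. Suppose now that $x_i\to w_i$ and that $y$ tends to a point of $\bb\Hy^n$. Since $n-1\geq3$, at least two of the $w_i$, $i\geq 2$, differ from the limit of $y$. Move $y$ to a fixed origin by isometries and pass to a subsequence. Then the corresponding two points $x_i$ converge to the same ideal point. As $\Theta$ is continuous and alternating, the norm of $\Theta(x_2,\ldots,x_n)$ at $y$ tends to zero. This proves both claims in (2).
\end{proof}

\subsection*{Triangles in the branched covering}
By Reshetnyak's majorization theorem \cite{Res} (see~\cite[Chapter 9]{AKP}), every geodesic triangle in $X$ is the boundary of a $1$-Lipschitz map defined on its solid comparison triangle in $\Hy^2$. The group $\Lambda$ acts freely on the unordered triples of distinct points of $\widetilde W$, so we may choose one such map for each triple, equivariantly.

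Compose this map with $D$ and orient the domain according to the order of the vertices. We obtain a $2$-current $U(x_0,x_1,x_2)$ in $\Hy^n$, which we take to be zero if two of the $x_i$ coincide. It is alternating and equivariant, and its mass is at most $\pi$. Its boundary is the image under $D$ of the geodesic triangle of $X$.

\begin{lemma}\label{pairing:lemma}
If $z$ is as in Lemma~\ref{cycle:lemma} and we write $\sigma=(x_0,\ldots,x_n)$, then
$$
\sum a_\sigma\,U(x_0,x_1,x_2)\big(\Theta(Dx_2,\ldots,Dx_n)\big)=\sum a_\sigma\vola(D\sigma)\ .
$$
\end{lemma}
\begin{proof}
Let $B(x_0,x_1)$ be the cone from $Dx_0$ over the image under $D$ of the geodesic of $X$ from $x_0$ to $x_1$. The current
$$U(x_0,x_1,x_2)-[Dx_0,Dx_1,Dx_2]-\delta B(x_0,x_1,x_2)$$
is closed and compactly supported, so it vanishes on closed forms. By Lemma~\ref{Theta:lemma}, the difference of the two sides is therefore the value on $z$ of the coboundary of the $\Lambda$-invariant cochain
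$$(x_0,\ldots,x_{n-1})\longmapsto B(x_0,x_1)\big(\Theta(Dx_1,\ldots,Dx_{n-1})\big)\ .$$
This cochain vanishes on $\bb z$, because $B=0$ on peripheral pairs.
\end{proof}

\section{Cocycles on ideal triangles}\label{cocycle:sec}
This section concerns only $\Hy^n$. The mass measure of a current $J$ is denoted by $|J|$, and $C$ denotes constants that may change from line to line.

\begin{defn}
A \emph{triangle cocycle} is an alternating $G$-equivariant map $J$ from regular triangles to $2$-currents of finite mass in $\Hy^n$, such that
$$\sum_{i=0}^3(-1)^iJ(u_0,\ldots,\widehat{u_i},\ldots,u_3)$$
is closed for every regular tetrahedron $(u_0,\ldots,u_3)$.

A \emph{test form} is a smooth closed $2$-form $\gamma$, bounded together with its covariant derivative, which is invariant under $s_{(012)}$ and satisfies $\int_{K_1}k^*\gamma\,dk=0$.
\end{defn}

The basic triangle cocycle is $J_0(T)=[T]$, the current of integration over $T$.

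\begin{prop}\label{degree:prop}
For every triangle cocycle $J$ there is a number $\lambda(J)$ such that
$$
J(T_0)(\gamma)=\lambda(J)\cdot\int_{T_0}\gamma
$$
for every test form $\gamma$.
\end{prop}

To prove this we first recover from $J$ a current along each edge. The number $\lambda(J)$ will be its flux.

\subsection*{Currents along the edges}
Let $e=(v,w)$ be an edge. The triangles containing $e$ are the triples $(v,w,v+w+\sqrt2a)$, where $a$ ranges over the unit sphere $S_e\cong S^{n-2}$ of the orthogonal complement of $e$. Two of them are faces of a regular tetrahedron exactly when the corresponding points of $S_e$ form an angle of $\pi/3$.

Repeated reflection of the triangle associated to $a$ in its sides gives a Farey tessellation of a plane $\Pi_a$. Consider the half of $\Pi_a$ that is bounded by $e$ and contains this triangle, and orient it so that its boundary is $e$. We set
$$
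H(e,a)=\sum_T J(T)\ ,
$$
where $T$ ranges over the oriented tiles of this half-plane.

The sum has locally finite mass. Indeed, if $\Gamma<G$ is discrete and $Q\subseteq\Hy^n$ is compact, then the number of $g\in\Gamma$ with $gy\in Q$ is bounded independently of $y$. Hence
\begin{equation}\label{locfin:eq}
\sum_{g\in\Gamma}|J(gT)|(Q)<\infty\ .
\end{equation}

\begin{lemma}\label{kappa:lemma}
The current $\kappa(e)=\bb H(e,a)$ does not depend on $a$. The map $\kappa$ is alternating and $G$-equivariant, and
$$
\bb J(u_0,u_1,u_2)=\kappa(u_0,u_1)+\kappa(u_1,u_2)+\kappa(u_2,u_0)\ .
$$
\end{lemma}
\begin{proof}
Suppose that $a,b\in S_e$ form an angle of $\pi/3$. The corresponding tetrahedron has dihedral angles $\pi/3$, so its images under reflections tile a $3$-dimensional subspace. The planes of its faces are unions of faces of this tiling, and they inherit the Farey tessellations described above. The wedge between the half-planes associated to $a$ and $b$ is a union of tetrahedra.

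Add up the closed currents associated to these tetrahedra. The sum converges absolutely on compact sets by~\eqref{locfin:eq}, and the interior faces cancel. We find that $H(e,a)-H(e,b)$ is closed. Since $n\geq4$, any two points of $S_e$ are joined by a sequence of steps of angle $\pi/3$. This proves the first assertion, and the second follows.

For the formula, observe that the half-plane bounded by $(u_0,u_1)$ which contains the triangle is the union of the triangle and of two half-planes, bounded by $(u_2,u_1)$ and $(u_0,u_2)$.
\end{proof}

For $y\in\Hy^n$, let $t_e(y)$ be the signed distance from the midpoint of $e$ to the orthogonal projection of $y$ on $e$. We write $t=t_{e_0}$ and $\kappa=\kappa(e_0)$.

\begin{lemma}\label{weight:lemma}
There is a measure $\mu$ on $\Hy^n$ such that $\int e^{-|t|}d\mu<\infty$ and
\begin{equation}\label{mu:eq}
|\kappa(\alpha)|\leq\int(|\alpha|+|d\alpha|)\,d\mu
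\end{equation}
for every compactly supported smooth $1$-form $\alpha$.
\end{lemma}
\begin{proof}
The idea is to compute $\kappa$ near a point $y$ by means of half-planes that are transverse to the direction of $y$.

Let $p_a$ be the orthogonal projection on $\Pi_a$, and let $q_a(y)$ be the hyperbolic tangent of the signed distance of $p_a(y)$ from $e_0$. Then $|dq_a|\leq1$. If $y$ is at distance $r$ from $e_0$ in the normal direction $b$, then $q_a(y)=\tanh r\,\langle a,b\rangle$.

Choose a smooth $\theta\geq0$ which is supported in $[-1/2,1/2]$ and equals $1$ on $[-1/4,1/4]$. The function $\int_{S_{e_0}}\theta(q_a)\,da$ is bounded away from zero, so we may set
$$\psi_a=\theta(q_a)\Big/\int_{S_{e_0}}\theta(q_b)\,db\ .$$
Then $\int\psi_a\,da=1$ and $|\psi_a|+|d\psi_a|\leq C$. Moreover, $\psi_a$ is supported in $V_a=\{y\mid d(p_a(y),e_0)\leq1\}$. By Lemma~\ref{kappa:lemma},
$$
\kappa(\alpha)=\int H(e_0,a)\big(d(\psi_a\alpha)\big)\,da\ .
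$$
So~\eqref{mu:eq} holds with $\mu=C\int 1_{V_a}|H(e_0,a)|\,da$.

By $K_1$-equivariance, it remains to show that $\int_{V_a}e^{-|t|}\,d|H(e_0,a)|$ is finite for one $a$. We take $a$ so that $T_0\subseteq\Pi_a$. For an unoriented edge $e$ of the Farey tessellation of $\Pi_a$, let $F_e(y)=e^{-|t_e(y)|}$ if $d(p_a(y),e)\leq1$, and $F_e(y)=0$ otherwise. The symmetry group of the tessellation acts transitively on its edges and on its tiles, with finite stabilizers. Therefore
$$
\int_{V_a}e^{-|t|}\,d|H(e_0,a)|\leq\sum_T\int F_{e_0}\,d|J(T)|=C\int\sum_eF_e\;d|J(T_0)|\ .
$$

We claim that $\sum_eF_e$ is bounded. This function factors through $p_a$, so we may work in the upper half-plane with the standard Farey tessellation. By symmetry it suffices to consider points with real part in $[0,1]$ and height $h\geq\sqrt3/2$. Only finitely many edges are involved when $h\leq3$. If $h>3$, the edges within distance $1$ are vertical, there are at most $3h$ of them, and each contributes at most $1/h$. This proves the claim and the lemma.
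\end{proof}

Using cutoff functions with bounded gradient, we extend $\kappa$ to all smooth $1$-forms for which the right-hand side of~\eqref{mu:eq} is finite. The bound~\eqref{mu:eq} still holds. By dominated convergence, $\kappa(d\varphi)=0$ whenever $\varphi$ and $d\varphi$ are bounded and $t$ is bounded on the support of $\varphi$. Hence there is a number $\lambda(J)$ such that
\begin{equation}\label{flux:eq}
\kappa\big(d(\varphi\circ t)\big)=\lambda(J)\big(\varphi(+\infty)-\varphi(-\infty)\big)
\end{equation}
for every smooth $\varphi\colon\R\to\R$ whose derivative has compact support. For $J=J_0$ the current $\kappa$ is integration along $e_0$, so $\lambda(J_0)=1$.

\subsection*{Primitives of test forms}
Let $\gamma$ be a test form. We denote by $o'$ the centre of $T_0$, and we set $\beta=I_{o'}\gamma$. This is a bounded primitive of $\gamma$, invariant under $s_{(012)}$.

\begin{lemma}\label{primitive:lemma}
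We have $\int_{K_1}k^*\beta\,dk=dF$ for a smooth function $F$, and there are constants $F_\pm$ such that
$$
|dF|+|F-F_\pm|\leq C(1+|t|)e^{-|t|}\qquad\text{where }\pm t\geq0\ .
$$
\end{lemma}
\begin{proof}
Let $o$ be the midpoint of $e_0$. Since $K_1$ fixes $o$, the $K_1$-average of $I_o\gamma$ vanishes. So the average of $\beta$ is that of the closed form $I_{o'}\gamma-I_o\gamma$, and we may write it as $dF$.

Let $y$ be a point at large distance $\rho$ from $o$, and let $\rho'=d(y,o')$. We compare the two integrals~\eqref{cone:eq} at $y$. The geodesics from $y$ to $o$ and to $o'$ are related by a rotation about $y$ through an angle of at most $Ce^{-\rho}$. At time $s\leq\min(\rho,\rho')$, this rotation moves a parallel frame along the geodesic by at most $Ce^{s-\rho}$. The Jacobi fields are parallel fields multiplied by
$$\frac{\sinh(\rho-s)}{\sinh\rho}\qquad\text{and}\qquad\frac{\sinh(\rho'-s)}{\sinh\rho'}\ .$$
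These factors are at most $e^{-s}$, and they differ by at most $Ce^{-\rho}$.

Since $\gamma$ and its covariant derivative are bounded, the two integrands differ by at most $Ce^{-\rho}$. The remaining interval has bounded length, and on it the integrand is also at most $Ce^{-\rho}$. Thus
$$|dF|\leq C(1+\rho)e^{-\rho}\ .$$
Enlarging $C$, we may assume that this holds at every point.

As $\rho\geq|t|$, the bound on $dF$ follows. If $\pm t(y)\geq0$, the ray from $y$ to the corresponding endpoint of $e_0$ stays in the half-space $\{\pm t\geq|t(y)|\}$. It therefore stays at distance at least $|t(y)|$ from $o$. Integrating the bound on $dF$ along this ray, we see that $F$ has a limit there, which differs from $F(y)$ by at most $C(1+|t(y)|)e^{-|t(y)|}$. Rays with the same endpoint are asymptotic, so they give the same limit $F_\pm$.
\end{proof}

\subsection*{Proof of Proposition~\ref{degree:prop}}
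Let $\chi$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $R\geq1$ we set
$$
\Phi_R=\prod_{e\subseteq T_0}\chi(t_e/R)\ ,\qquad\Psi_R=\chi(t/R)^2\ ,
$$
where the product is over the three sides of $T_0$. Since $|d\Phi_R|\leq C/R$, Lemma~\ref{kappa:lemma} and invariance under $s_{(012)}$ give
\begin{equation}\label{first:eq}
J(T_0)(\gamma)=\lim_{R\to\infty}J(T_0)\big(d(\Phi_R\beta)\big)=3\lim_{R\to\infty}\kappa(\Phi_R\beta)\ .
\end{equation}

We claim that
\begin{equation}\label{cutoff:eq}
|\Phi_R-\Psi_R|+|d(\Phi_R-\Psi_R)|\leq Ce^{-|t|}\ ,
\end{equation}
with $C$ independent of $R$. This is clear where $|t|\leq2$, and by symmetry we may assume that $t\geq2$. In the upper half-space, put $w_1$ at infinity and $w_0,w_2$ at points $x,x'$ with $|x-x'|=1$. Up to sign, the three functions $t_e$ are
$$
t=\log|y-x|\ ,\qquad t'=\log|y-x'|\ ,\qquad t-t'\ .
$$
The function $t-t'$ and its hyperbolic gradient are bounded by $Ce^{-t}$, and $|t-t'|\leq1$. So $\Phi_R-\Psi_R=\chi(t/R)\big(\chi(t'/R)-\chi(t/R)\big)$, and~\eqref{cutoff:eq} follows.

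The left-hand side of~\eqref{cutoff:eq} tends to zero pointwise as $R\to\infty$. By Lemma~\ref{weight:lemma} and dominated convergence, we may replace $\Phi_R$ with $\Psi_R$ in the last term of~\eqref{first:eq}. Both $\kappa$ and $\Psi_R$ are $K_1$-invariant, so Lemma~\ref{primitive:lemma} gives
$$
\kappa(\Psi_R\beta)=\kappa(\Psi_R\,dF)=-\kappa(F\,d\Psi_R)\ .
$$
The form $d\Psi_R$ is supported in $\{R\leq|t|\leq2R\}$ and has norm at most $C/R$. On each of the two halves of this set, the form $(F-F_\pm)\,d\Psi_R$ and its differential are bounded by $Ce^{-|t|}$. Their contribution tends to zero by Lemma~\ref{weight:lemma}. Together with~\eqref{flux:eq}, this shows that
$$
J(T_0)(\gamma)=3\lambda(J)(F_+-F_-)\ .
$$
The constants $F_\pm$ depend only on $\gamma$. Applying the same formula to $J_0$, we get $3(F_+-F_-)=\int_{T_0}\gamma$, and the proposition is proved.\qed

\subsection*{Two test forms}
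Let $\Pi$ be the oriented plane of $T_0$, and let $\omega_\Pi$ be the pullback of its area form under orthogonal projection. At distance $r$ from $\Pi$, the comass of $\omega_\Pi$ is $\cosh^{-2}r$. The reflection in $K_1$ that exchanges the two halves of $\Pi$ changes the sign of $\omega_\Pi$. So $\omega_\Pi$ is a test form, and $\int_{T_0}\omega_\Pi=\pi$.

\begin{prop}\label{transfer:prop}
If $J$ is a triangle cocycle and $J(T_0)\big(\Theta(w_2,\ldots,w_n)\big)=v_n$, then $J(T_0)(\omega_\Pi)=\pi$.
\end{prop}
\begin{proof}
Let $\gamma$ be the $K_2$-average of $\Theta(w_2,\ldots,w_n)$. It is closed and has bounded derivatives. For $j\geq3$, the reflection $r_j\in K_2$ changes the sign of the $j$-th term of~\eqref{Theta:eq}, by~\eqref{equivA:eq}. Hence $\gamma$ is also the $K_2$-average of $A(w_3,\ldots,w_n)$.

The latter form is invariant under $s_{(012)}$, which normalizes $K_2$, and it changes sign under $r_2\in K_1$. Since $K_2\subseteq K_1$, it follows that $\gamma$ is a test form.

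Now $J(T_0)$ and $[T_0]$ are $K_2$-invariant, so $J(T_0)(\gamma)=v_n=\int_{T_0}\gamma$. Proposition~\ref{degree:prop} gives $\lambda(J)=1$, and we conclude by applying it to $\omega_\Pi$.
\end{proof}

\section{Proof of Theorems~\ref{main:thm} and~\ref{drill:thm}}\label{proof:sec}
The argument is by contradiction. The triangles of a sequence of efficient cycles average to a triangle cocycle. By Proposition~\ref{transfer:prop} they must have the largest possible area, so they converge to isometric lifts of ideal triangles. Some of these ideal triangles cross $\widetilde\Sigma$, which is incompatible with Lemma~\ref{X:lemma}.

Suppose then that one of the theorems fails for some $n$ and $c$. There are $M_j,\Sigma_j,W_j,d_j$ as in Section~\ref{prelim:sec} such that
$$
\dens(M_j,\Sigma_j)\geq c\ ,\qquad\limsup_j\frac{\|W_j,\bb W_j\|}{d_j\vol(M_j)}\leq\frac1{v_n}\ .
$$
Rescaling the chains of Lemma~\ref{cycle:lemma} and using Theorem~\ref{HM:thm}, we obtain chains $z_j=\sum a_\sigma\sigma$ with
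\begin{equation}\label{efficient:eq}
\sum|a_\sigma|=1\ ,\qquad\sum a_\sigma\vola(D\sigma)\longrightarrow v_n\ .
\end{equation}
We regard $\sigma=(x_0,\ldots,x_n)$ as a random simplex with law $|a_\sigma|$, and we denote expectation by $\E$. We usually omit the index $j$, and limits are taken as $j\to\infty$.

By~\eqref{efficient:eq} and Theorem~\ref{HM:thm}, we may choose elements $g_\sigma\in G$, equivariantly in $\sigma$, such that $g_\sigma^{-1}Dx_i\to w_i$ in probability for every $i$. Moreover, $\epsilon(g_\sigma)$ is the sign of $a_\sigma$ with probability tending to $1$.

\begin{lemma}\label{coupling:lemma}
For each $i$ there is a pair $(\sigma,\sigma')$ of random simplices, each with the above law, such that:
\begin{enumerate}
\item $\sigma$ and $\sigma'$ have the same $i$-th face with probability tending to $1$;
\item $g_\sigma^{-1}g_{\sigma'}\to r_i$ in probability.
\end{enumerate}
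For each permutation $\tau$, the simplex $\sigma^\tau=(x_{\tau(0)},\ldots,x_{\tau(n)})$ has the same law as $\sigma$, and $g_\sigma^{-1}g_{\sigma^\tau}\to s_\tau$ in probability.
\end{lemma}
\begin{proof}
A simplex with a peripheral $(n-1)$-face has $\vola(D\sigma)=0$. So the norm of $\bb z_j$ tends to zero, by~\eqref{efficient:eq}. Since $z_j$ is alternating, the same is true for the chain obtained by taking only the $i$-th faces. For each orbit of faces, match the positive weights of the simplices having that $i$-th face with the negative ones, as far as possible. The unmatched weight tends to zero, and we pair it arbitrarily.

With probability tending to $1$, the isometry $g_\sigma^{-1}g_{\sigma'}$ reverses the orientation and sends a point close to $w_l$ to a point close to $w_l$, for every $l\neq i$. There are at least three such indices $l$, so these isometries stay in a compact set. Any limit fixes the $w_l$, $l\neq i$, and so it equals $r_i$. The last assertion is proved in the same way.
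\end{proof}

Fix an oriented ideal triangle $\Delta\subseteq\Hy^2$. Let $\mathcal Z$ be the space of $1$-Lipschitz maps $\Delta\to\Hy^n$, with the topology of locally uniform convergence, compactified by one point $\infty$. We associate to $h\in\mathcal Z$ the current $h_*[\Delta]$, and to $\infty$ the zero current. This assignment is weakly continuous, because Jacobians are weakly continuous and $\Delta$ has finite area.

Embed the comparison triangle of $(x_0,x_1,x_2)$ isometrically in $\Delta$, preserving the orientation, and precompose its Reshetnyak map with the nearest point retraction. We obtain a map $u_\sigma\colon\Delta\to X$, and
$$h_\sigma=g_\sigma^{-1}\circ D\circ u_\sigma\in\mathcal Z\ ,\qquad (h_\sigma)_*[\Delta]=(g_\sigma^{-1})_*U(x_0,x_1,x_2)\ .$$

Let also $\calS_\sigma$ be the set of components of $g_\sigma^{-1}\widetilde\Sigma$. We regard it as a point of the compact space of closed sets of $(n-2)$-planes, with the Chabauty topology. After passing to a subsequence, $(h_\sigma,\calS_\sigma)$ converges in law to a random pair $(h,\calS)$.

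\begin{lemma}\label{limit:lemma}
There is a triangle cocycle $J$ with $J(T_0)=\E\,h_*[\Delta]$, and it satisfies $J(T_0)(\omega_\Pi)=\pi$.
\end{lemma}
\begin{proof}
The current $L=\E\,h_*[\Delta]$ has mass at most $\pi$, and it is the weak limit of $\E\,(g_\sigma^{-1})_*U(x_0,x_1,x_2)$. For $i\geq3$, simplices with the same $i$-th face have the same vertices $x_0,x_1,x_2$. So Lemma~\ref{coupling:lemma} shows that $L$ is invariant under $r_3,\ldots,r_n$. By Lemma~\ref{dense:lemma}, it is invariant under $K_2$. We may thus define $J(gT_0)=g_*L$ for $g\in G$.

The last assertion of Lemma~\ref{coupling:lemma} shows that
$$
J(w_k,w_l,w_m)=\lim\E\,(g_\sigma^{-1})_*U(x_k,x_l,x_m)
$$
for all distinct $k,l,m$. The currents $U$ are alternating, and their alternating sum over the faces of $(x_0,x_1,x_2,x_3)$ is closed. Hence $J$ is a triangle cocycle.

By Lemma~\ref{pairing:lemma}, together with~\eqref{equivA:eq} and~\eqref{efficient:eq},
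$$
\E\Big[\operatorname{sign}(a_\sigma)\,\epsilon(g_\sigma)\cdot(h_\sigma)_*[\Delta]\big(\Theta(g_\sigma^{-1}Dx_2,\ldots,g_\sigma^{-1}Dx_n)\big)\Big]\longrightarrow v_n\ .
$$
The masses and the forms are uniformly bounded. By Lemma~\ref{Theta:lemma}(2), the left-hand side converges to $L\big(\Theta(w_2,\ldots,w_n)\big)$. Now Proposition~\ref{transfer:prop} applies.
\end{proof}

\begin{lemma}\label{isometry:lemma}
Almost surely, $h$ is an isometry of $\Delta$ onto $T_0$.
\end{lemma}
\begin{proof}
The area of $\Delta$ is $\pi$, and $h^*\omega_\Pi$ is bounded by the area form of $\Delta$. So Lemma~\ref{limit:lemma} implies that, almost surely, $h\neq\infty$ and $h^*\omega_\Pi$ equals the area form almost everywhere. Such a map takes values in $\Pi$, and its differential is almost everywhere an orientation-preserving isometry. By Weyl's lemma it is holomorphic on the interior of $\Delta$. It is therefore the restriction of an isometry $\Hy^2\to\Pi$.

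Thus $J(T_0)$ is integration over $\Pi$ with the integrable density $m(y)=\operatorname{Prob}(y\in h(\Delta))$. By equivariance, each $J(T)$ is supported in the plane of $T$. The cocycle condition on $(w_0,w_1,w_2,w_3)$ then shows that $\bb J(T_0)$ is supported in the intersection of $\Pi$ with the planes of the other three faces, that is, in the sides of $T_0$.

Hence $m$ is almost everywhere constant on each of the three half-planes forming $\Pi\setminus T_0$. These have infinite area, so $m$ vanishes almost everywhere on them. Therefore $h(\Delta)=T_0$ almost surely.
\end{proof}

\begin{lemma}\label{crossing:lemma}
With positive probability, $\calS$ contains a plane that meets the interior of $T_0$ transversely.
\end{lemma}
\begin{proof}
Let $\Omega$ be the $1$-neighbourhood of $\Sigma$. By Lemma~\ref{cycle:lemma}(3) and~\eqref{efficient:eq},
$$\liminf\E\,|\vola^\Omega(D\sigma)|\geq cv_n\ .$$
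Choose a closed ball $Q$ such that $[w_0,\ldots,w_n]\setminus Q$ has volume less than $cv_n/2$. With probability tending to $1$, the same bound holds for the simplex spanned by $g_\sigma^{-1}D\sigma$. So, with probability at least $c/2-o(1)$, some plane of $\calS_\sigma$ is within distance $1$ of $Q$. This is a closed condition, hence $\calS\neq\emptyset$ with probability at least $c/2$.

By Lemma~\ref{coupling:lemma}, the law of $\calS$ is invariant under $r_0,\ldots,r_n$. By Lemma~\ref{dense:lemma}, it is $G$-invariant. The planes meeting the interior of $T_0$ transversely form a nonempty open set, and countably many translates of this set cover the space of all $(n-2)$-planes. The conclusion follows.
\end{proof}

By Lemmas~\ref{isometry:lemma} and~\ref{crossing:lemma}, the support of the limit law contains a pair $(h,\calS)$ in which $h$ is an isometry onto $T_0$ and some $P\in\calS$ meets the interior of $T_0$ transversely. There are therefore simplices $\sigma_j$ of $z_j$ and planes $P_j\in\calS_{\sigma_j}$ such that $h_{\sigma_j}\to h$ locally uniformly and $P_j\to P$.

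Let $\ell$ be a small circle in $\Delta$ around the point $h^{-1}(P)$. The loop $h\circ\ell$ has linking number $\pm1$ with $P$. For large $j$, the loop $h_{\sigma_j}\circ\ell$ is thus disjoint from $P_j$ and has linking number $\pm1$ with it. In other words, the image under $D$ of the loop $u_{\sigma_j}\circ\ell$ of $X$ has linking number $\pm1$ with the component $g_{\sigma_j}P_j$ of $\widetilde\Sigma$. This contradicts Lemma~\ref{X:lemma}, and Theorems~\ref{main:thm} and~\ref{drill:thm} are proved.\qed

\begin{thebibliography}{FGM}

\bibitem[AB]{AB} S.~Alexander and R.~Bishop, \emph{Curvature bounds for warped products of metric spaces}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem[AKP]{AKP} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov geometry: foundations}, Amer. Math. Soc., 2024.

\bibitem[Bel]{Bel} I.~Belegradek, \emph{Rigidity and relative hyperbolicity of real hyperbolic hyperplane complements}, Pure Appl. Math. Q. \textbf{8} (2012).

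\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BFP]{BFP} M.~Bucher, R.~Frigerio and C.~Pagliantini, \emph{A quantitative version of a theorem by Jungreis}, arXiv:1503.03837.

\bibitem[Dup]{Dupont} J.~Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology \textbf{15} (1976).

\bibitem[FFM]{FFM} S.~Francaviglia, R.~Frigerio and B.~Martelli, \emph{Stable complexity and simplicial volume of manifolds}, J. Topol. \textbf{5} (2012).

\bibitem[FGM]{FGM} R.~Frigerio, E.~Grammatica and B.~Martelli, \emph{Efficient cycles of hyperbolic manifolds}, Pacific J. Math. (2024).

\bibitem[FM1]{FM1} K.~Fujiwara and J.~F.~Manning, \emph{{\rm CAT}$(0)$ and {\rm CAT}$(-1)$ fillings of hyperbolic manifolds}, arXiv:0901.0056.

\bibitem[FM2]{FM2} K.~Fujiwara and J.~F.~Manning, \emph{Simplicial volume and fillings of hyperbolic manifolds}, arXiv:1012.1039.

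\bibitem[Gro]{Gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem[GT]{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987).

\bibitem[HM]{HM} U.~Haagerup and H.~Munkholm, \emph{Simplices of maximal volume in hyperbolic $n$-space}, Acta Math. \textbf{147} (1981).

\bibitem[Ham]{Ham} U.~Hamenst\"adt, \emph{The geometry of branched coverings of hyperbolic manifolds}, arXiv:2605.01027.

\bibitem[Jun]{Jung} D.~Jungreis, \emph{Chains that realize the Gromov invariant of hyperbolic manifolds}, Ergodic Theory Dynam. Systems \textbf{17} (1997).

\bibitem[Res]{Res} Yu.~G.~Reshetnyak, \emph{Inextensible mappings in a space of curvature no greater than $K$}, Siberian Math. J. \textbf{9} (1968).

\bibitem[Thu]{Thurston} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

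\bibitem[Yam]{Yam} T.~Yamaguchi, \emph{Simplicial volumes of Alexandrov spaces}, Kyushu J. Math. \textbf{51} (1997).

\end{thebibliography}

\end{document}
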